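\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand\Z{\mathbf Z}
\newcommand\Q{\mathbf Q}
\newcommand\C{\mathbf C}
\newcommand\D{\mathcal D}
\newcommand\rk{\operatorname{rk}}

\begin{document}
\title{On Artin groups, link-homotopy and the Atiyah conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Artin groups by means of the commutator calculus of braids up to link-homotopy. First, we classify the finite subgroups of the quotient of a spherical Artin group by any term of the rational lower central series of its pure subgroup. These quotients are torsion-free from an explicit term on. Second, we deduce that every Artin group of FC type, and in particular every spherical Artin group, satisfies the strong Atiyah conjecture, and that its group algebra over any field embeds in a division ring.
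\end{abstract}
\maketitle

\section{Introduction}

The \emph{strong Atiyah conjecture} goes back to a question raised by Atiyah in 1976 \cite{At}. For a torsion-free group $G$, it predicts that every matrix over $\C[G]$ has integral von Neumann rank. It implies Kaplansky's \emph{zero-divisor conjecture} for $\C[G]$. Neither statement is known to pass from a subgroup of finite index to a torsion-free overgroup. In positive characteristic, a recent preprint even announces a torsion-free group whose group algebra is not directly finite, and so has zero divisors \cite{OA}. We consider these two conjectures for Artin groups.

\

Linnell and Schick \cite{LS} proved the Atiyah conjecture for braid groups, by showing that they are residually torsion-free virtually nilpotent. Their argument is cohomological. It uses the decomposition of the pure braid group as an iterated extension of free groups, which comes from the braid arrangement being of fiber type. The reflection arrangements of types $D$, $E$, $F$ and $H$ are not of this kind. The conjecture also holds for right-angled Artin groups \cite{LOS} and for locally indicable groups \cite{JL}, hence for even Artin groups of FC type \cite{BMP}. To our knowledge it was open, for instance, in types $D_n$ $(n\geq5)$, $E_6$, $E_7$ and $E_8$. In the last three types the same is true of the zero-divisor conjecture, since left-orderability is not available; see \cite{MR}. Our main result settles both conjectures for all Artin groups of \emph{FC type}, the second one over every field (Theorem \ref{thmatiyah}).

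\

The proof goes through a problem about torsion. Let $A$ be a spherical Artin group, $P$ its pure subgroup, and $\Gamma_kP$ the rational lower central series of $P$. What are the finite subgroups of $A/\Gamma_kP$? For braid groups, Gon\c calves, Guaschi and Ocampo determined the torsion for $k=2$ \cite{GGO1} and for $k=3$ \cite{GGO2}. Marin \cite{Ma2} and Beck and Marin \cite{BM} treated $k=2$ for all reflection groups. Our second result answers the question for every $k$ and every spherical type (Theorem \ref{thmfinite}). For Weyl groups, the finite subgroups correspond to the subgroups of the Weyl group of order prime to $k!$.

\

Our tool comes from Milnor's \emph{link-homotopy} \cite{Mi}, in the form given to it by Graff \cite{G1}. In that calculus, commutators with a repeated strand are discarded, the remaining ones are sorted by their \emph{support}, and braids act linearly on what is left. We carry it over to reflection groups. The linear action obstructs the lifting of elements of prime order. Supports, now taken to be subspaces spanned by roots, show that a finite subgroup lifts whenever its action on small supports allows it.

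\

The paper has three further sections.

Section \ref{seccalc} sets up the calculus. We recall why a cyclic braid has infinite order up to link-homotopy, prove a dihedral counterpart, and decompose the Lie ring of $P$ according to supports.

Section \ref{secsph} deals with spherical Artin groups. Every element of prime order $p$ of a finite Coxeter group rotates a $p$-gon whose sides and diagonals are parallel to roots (Lemma \ref{lempolygon}). This lets us compare $A$ with the braid group on $p$ strands, and leads to the classification of finite subgroups.

Section \ref{secfc} is about group algebras. The spherical case combines Section \ref{secsph} with a theorem of Marin \cite{Ma1}. We reach FC type by induction, using coproducts of division rings. The idea of comparing such coproducts with Hughes-free division rings is taken from Fisher and S\'anchez-Peralta \cite{FS}; see also \cite{SP}.

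\section{Commutator calculus up to link-homotopy}\label{seccalc}

After fixing notation, we prove two obstructions to torsion and introduce supports.

\subsection{General definitions}

Let $(W,S)$ be a Coxeter system, with $S$ finite and Coxeter matrix $(m_{st})$. Let $A$ be its Artin group. The \emph{pure Artin group} $P$ is the kernel of $A\to W$. For a subgroup $F\leq W$ we write $A^F$ for its preimage in $A$. A subset $T\subset S$ defines groups $W_T$, $A_T$ and $P_T$, which embed in $W$, $A$ and $P$ \cite{vdL}.

\begin{defn}
A subset $T$ is \emph{spherical} if $W_T$ is finite, and $A$ is \emph{spherical} if $S$ is. The group $A$ is \emph{of FC type} if every subset $T$ with $m_{st}<\infty$ for all $s,t\in T$ is spherical.
\end{defn}

\begin{defn}
Let $G=\gamma_1G\supset\gamma_2G\supset\cdots$ be the lower central series of a group $G$. We denote by $\Gamma_kG$ the subgroup of elements having a positive power in $\gamma_kG$. We set $L_j(G)=\Gamma_jG/\Gamma_{j+1}G$ and $L(G)=\bigoplus_jL_j(G)$.
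\end{defn}

The group $G/\Gamma_kG$ is the largest torsion-free nilpotent quotient of $G$ of class less than $k$, and homomorphisms preserve the series $\Gamma_k$. The Lie ring $L(G)$ is torsion-free, and $L(G)\otimes\Q$ is generated in degree one. We have $\Gamma_k=\gamma_k$ for the product of a free group with $\Z$, and for the pure braid group $PB_n$ \cite{FR}.

When $W$ is finite, we let it act on the Euclidean space $V$ spanned by its roots. Let $M\subset V\otimes\C$ be the complement of the complexified reflecting hyperplanes. Then $W$ acts freely on $M$, and $P=\pi_1(M)$ and $A^F=\pi_1(M/F)$ by \cite{Br}.

\subsection{Two obstructions to torsion}

Let $\mathcal A$ be the quotient of $\Z\langle X_1,\ldots,X_n\rangle$ by the monomials in which some variable is repeated. The monomials without repeats form a basis of $\mathcal A$. The \emph{reduced Magnus expansion} is the homomorphism $\mu$ from the free group on $x_1,\ldots,x_n$ to $\mathcal A^\times$ given by $\mu(x_i)=1+X_i$.

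Under the Artin action, a braid $\beta\in B_n$ fixes $x_1\cdots x_n$ and sends $x_i$ to a conjugate of $x_{\pi(i)}$, where $\pi$ is its permutation. Each ideal $(X_i)$ has square zero, so the rule $X_i\mapsto\mu(\beta(x_i))-1$ defines an action of $B_n$ on $\mathcal A$ by ring automorphisms. This is the associative form of the linearized homotopy Artin representation of \cite{G1}.

The next statement is a special case of Graff's theorem that homotopy braid groups are torsion-free \cite{G2}, which extends a result of Humphries \cite{Hum}. We include a short proof, also based on the Artin action, and claim no originality for it.

\begin{prop}\label{propcycle}
Let $n\geq2$. A braid $\beta\in B_n$ whose permutation is an $n$-cycle has infinite order in $B_n/\Gamma_nPB_n$.
\end{prop}
\begin{proof}
Let $\mathfrak m=(X_1,\ldots,X_n)$. Pure braids act trivially on the successive quotients of the flag $\mathfrak m\supset\mathfrak m^2\supset\cdots\supset\mathfrak m^{n+1}=0$, and these quotients are free abelian. So $PB_n$ acts on $\mathcal A$ through a torsion-free nilpotent group of class less than $n$, and $\Gamma_nPB_n$ acts trivially.

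Suppose that $\beta$ has finite order modulo $\Gamma_nPB_n$. Then the pure braid $\beta^n$ lies in $\Gamma_nPB_n$, so we may set $Y_j=\beta^j(X_1)$ for $j\in\Z/n$. Each $Y_j$ is conjugate to $X_{\pi^j(1)}$. By triangularity, the monomials without repeats in the $Y_j$ form a basis of $\mathcal A$. The braid $\beta$ permutes this basis, and its orbits on the monomials of length $n$ all have size $n$.

Expand $\delta=\mu(x_1\cdots x_n)$ in this basis, and let $c$ be the sum of the coefficients of the monomials of length $n$. Since $\beta$ fixes $\delta$, the integer $c$ is divisible by $n$. Now pass to the commutative quotient $\Z[X_1,\ldots,X_n]/(X_1^2,\ldots,X_n^2)$, where $Y_j$ becomes $X_{\pi^j(1)}$. There $c$ is the coefficient of $X_1\cdots X_n$ in $\prod(1+X_i)$. Hence $c=1$, a contradiction.
\end{proof}

For dihedral groups the obstruction appears earlier in the series. Let $p$ be an odd prime. The Artin group of type $I_2(p)$, on generators $s$ and $t$, is the amalgam $\langle\Delta,a\mid\Delta^2=a^p\rangle$, where $a=st$ and $b:=\Delta a\Delta^{-1}=ts$. The preimage of the rotation subgroup is therefore
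$$G=\langle a,b\mid a^p=b^p\rangle.$$
The pure Artin group $G_0$ is the kernel of the map $G\to\Z/p$ given by $a\mapsto1$, $b\mapsto-1$. It is the fundamental group of the complement of $p$ lines through the origin of $\C^2$, so it is the product of a free group with $\Z$.

\begin{prop}\label{propdihedral}
An element of $G\setminus G_0$ has infinite order in $G/\Gamma_3G_0$.
\end{prop}
\begin{proof}
Otherwise, after taking a power, we find $g\in G$ mapping to $1\in\Z/p$ with $g^p\in\Gamma_3G_0=\gamma_3G_0$. Let $i$ and $j$ be the exponent sums of $a$ and $b$ in a word for $g$. Then $i-j\equiv1\pmod p$. The homomorphism $G\to\Z$ given by $a,b\mapsto1$ kills $g^p$, so $i+j=0$. Thus $j(j+1)\equiv-1/4\not\equiv0\pmod p$.

Let $\mathcal B$ be the quotient of $\mathbf F_p\langle x,y\rangle$ by $x^p$, by $(x-y)^p$, by the monomials of degree greater than $p$, and by the monomials containing $y$ at least three times. Send $a$ to $1+x$ and $b$ to $(1+y)(1+x)^{-1}$. Both images have trivial $p$-th power, so we obtain a homomorphism $G\to\mathcal B^\times$. Modulo the ideal $(y)$ it factors through $\Z/p$. Hence $G_0$ maps into $1+(y)$, and $\gamma_3G_0$ maps into $1+(y)^3=\{1\}$.

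Let $S_r$ be the sum of the monomials of degree $p$ containing $y$ exactly $r$ times. Among the monomials of degree $p$ containing $y$ once or twice, the only relation in $\mathcal B$ is $S_1=S_2$. In particular $S_2\neq0$. The image of $g$ is $1+x+jy$ plus terms of higher degree. So the image of $g^p$ is
$$1+(x+jy)^p=1+jS_1+j^2S_2=1+j(j+1)S_2\neq1,$$
a contradiction.
\end{proof}

\subsection{Supports}

In this subsection $W$ is finite and $L=L(P)$. The group $W$ acts on $L$ by conjugation. The degree one part $L_1=H_1(M)$ is generated by the classes $t_\alpha=t_{-\alpha}$ of the meridians of the hyperplanes $\alpha^\perp$, and $wt_\alpha=t_{w\alpha}$.

\begin{defn}
A \emph{root subspace} is a subspace of $V$ spanned by roots. The \emph{support} of an iterated bracket of $t_{\alpha_1},\ldots,t_{\alpha_j}$ is the root subspace spanned by $\alpha_1,\ldots,\alpha_j$.
\end{defn}

For a root subspace $U$, let $M_U\subset U\otimes\C$ be the complement of the hyperplanes $\alpha^\perp$ with $\alpha\in U$, and let $P_U=\pi_1(M_U)$. Orthogonal projection gives a map $\pi_U:M\to M_U$, equivariant under the stabilizer of $U$. It plays the role of forgetting strands.

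\begin{lem}\label{lemsupport}
There is a graded decomposition $L=\bigoplus_UL^U$, indexed by the root subspaces, with the following properties.
\begin{enumerate}
\item The space $L^U\otimes\Q$ is spanned by the brackets of support $U$. In particular $wL^U=L^{wU}$, and $L^U_j=0$ if $\dim U>j$.
\item The projection $\varepsilon_U:L\to L^U$ factors through $\pi_U:L\to L(P_U)$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a point of $U^\perp$ lying only on the hyperplanes $\alpha^\perp$ with $\alpha\in U$. The intersection of $M$ with a small ball around it is homotopy equivalent to $M_U$ via $\pi_U$. This gives a section $\iota_U:P_U\to P$ of $\pi_U$, which sends meridians to meridians.

The Lie endomorphism $e_U=\iota_U\pi_U$ of $L$ fixes $t_\alpha$ if $\alpha\in U$ and kills it otherwise. So it fixes the brackets with support contained in $U$ and kills all other brackets. Define recursively $\varepsilon_U=e_U-\sum_{U'\subsetneq U}\varepsilon_{U'}$. By induction, $\varepsilon_U$ fixes the brackets of support $U$ and kills all others. Brackets span $L\otimes\Q$, and $L$ is torsion-free. Hence the $\varepsilon_U$ are orthogonal idempotents with sum $1$, and $\varepsilon_U=\varepsilon_Ue_U$. We take $L^U=\varepsilon_UL$.
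\end{proof}

\section{Nilpotent quotients of spherical Artin groups}\label{secsph}

Throughout this section $W$ is finite. Since $P/\Gamma_kP$ is torsion-free, every finite subgroup of $A/\Gamma_kP$ injects into $W$. We say that a subgroup of $W$ \emph{lifts} to $A/\Gamma_kP$ if it is the image of a finite subgroup. Our aim is to decide when this happens.

\subsection{Elements of prime order}

Table \ref{tabsylow} lists the primes $p\geq5$ dividing the order of an exceptional group, together with a reflection subgroup of index prime to $p$. There is no such prime for $F_4$. By Sylow's theorem, every $p$-element of $W$ is conjugate into the listed subgroup.

\begin{table}[!htbp]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$W$&$|W|$&$p$&reflection subgroup\\
\hline\hline
$E_6$&$2^7\cdot3^4\cdot5$&$5$&$A_5$\\
$E_7$&$2^{10}\cdot3^4\cdot5\cdot7$&$5,\ 7$&$A_7$\\
$E_8$&$2^{14}\cdot3^5\cdot5^2\cdot7$&$5$&$A_4\times A_4$\\
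$E_8$&$2^{14}\cdot3^5\cdot5^2\cdot7$&$7$&$A_8$\\
$H_3$&$2^3\cdot3\cdot5$&$5$&$I_2(5)$\\
$H_4$&$2^6\cdot3^2\cdot5^2$&$5$&$I_2(5)\times I_2(5)$\\
\hline
\end{tabular}
\vspace{0.1cm}
\caption{Reflection subgroups containing a Sylow $p$-subgroup.}\label{tabsylow}
\end{table}

\begin{lem}\label{lempolygon}
Let $w\in W$ have prime order $p$. There is a vector $\ell\in V$ such that $w^i\ell-w^j\ell$ is a non-zero multiple of a root whenever $i\not\equiv j\pmod p$.
\end{lem}
\begin{proof}
Suppose first that $p\leq3$. The pointwise stabilizer of a subspace is generated by reflections, so some root $\alpha$ is orthogonal to the fixed space of $w$. The vector $\alpha+w\alpha+\cdots+w^{p-1}\alpha$ is both in this space and orthogonal to it, hence is zero. If $p=2$, take $\ell=\alpha$. If $p=3$, take $\ell=\alpha-w^2\alpha$. Then $\ell-w\ell=3\alpha$, and the other differences follow by applying $w$.

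Suppose now that $p\geq5$. We may conjugate $w$, replace $W$ by a reflection subgroup containing $w$, and pass to an irreducible factor in which $w$ is non-trivial. By Table \ref{tabsylow}, this leaves the classical and dihedral types.

In types $A$, $B$ and $D$, the element $w$ is a signed permutation of an orthonormal basis, and its underlying permutation has a $p$-cycle. Let $\ell$ be the projection to $V$ of a basis vector in this cycle. The differences have the form $\pm e_a\pm e_b$ with $a\neq b$, with opposite signs in type $A$, so they are multiples of roots.

In type $I_2(m)$, the element $w$ is a rotation. Let $\ell\neq0$ be fixed by a reflection $s$. For $j\not\equiv0$, the reflection $w^js$ sends $\ell$ to $w^j\ell\neq\ell$, so $\ell-w^j\ell$ is a non-zero multiple of its root.
\end{proof}

\begin{prop}\label{propprime}
The group $A/\Gamma_kP$ has no element of prime order $p\leq k$. In particular it is torsion-free as soon as $k$ is at least the largest prime dividing $|W|$.
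\end{prop}
\begin{proof}
Suppose that $g\in A$ has order $p\leq k$ modulo $\Gamma_kP$. Its image $w\in W$ has order $p$. With $\ell$ as in Lemma \ref{lempolygon}, the formula
$$z\longmapsto\big(\langle w^j\ell,z\rangle\big)_{j\in\Z/p}$$
defines a map from $M$ to the space of ordered configurations of $p$ points of $\C$. It turns $w$ into a cyclic shift of the points. So it induces a homomorphism $A^{\langle w\rangle}\to B_p$ which sends $P$ into $PB_p$, and $g$ to a braid $\beta$ whose permutation is a $p$-cycle. Then $\beta^p\in\Gamma_kPB_p\subset\Gamma_pPB_p$, against Proposition \ref{propcycle}.
\end{proof}

Marin \cite{Ma1} proved that the pure Artin group of any spherical type is residually torsion-free nilpotent, that is, $\bigcap_k\Gamma_kP=1$. We obtain the following consequence.

\begin{cor}
Every spherical Artin group is residually torsion-free virtually nilpotent.\qed
\end{cor}

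\subsection{Classification of finite subgroups}

\begin{defn}
A subgroup $F\leq W$ is \emph{$k$-admissible} if, whenever $w\in F$ preserves a root subspace $U$ with $\dim U<k$, it acts on $U$ as the identity.
\end{defn}

\begin{thm}\label{thmfinite}
For every $k\geq1$, the projection to $W$ induces a bijection between the conjugacy classes of finite subgroups of $A/\Gamma_kP$ and the conjugacy classes of $k$-admissible subgroups of $W$.
\end{thm}
\begin{proof}
Let $F$ be $k$-admissible. We show by induction on $j\leq k$ that $A^F/\Gamma_jP\to F$ has a section, unique up to conjugation by $P$. This is clear for $j=1$. Assume it for some $j<k$, and let $\sigma$ be a section at level $j$.

Write $F_U$ for the stabilizer of $U$ in $F$. By Lemma \ref{lemsupport}, the $F$-module $L_j$ is the direct sum of the modules induced from the $F_U$-modules $L_j^U$, where $U$ runs over representatives of the orbits of root subspaces of dimension at most $j$. For these, $F_U$ acts trivially on $U$, hence on $L^U_j$. Shapiro's lemma gives
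$$H^*(F;L_j)\cong\bigoplus_UH^*(F_U;L^U_j),$$
where the components of the isomorphism are restriction followed by $\varepsilon_U$. As $L_j^U$ is a torsion-free trivial module, $H^1(F;L_j)=0$. This gives uniqueness at level $j+1$.

Let $o\in H^2(F;L_j)$ be the obstruction to lifting $\sigma$ to level $j+1$. Since $F_U$ acts trivially on $U$, the map $\pi_U$ descends to $M/F_U$. So it extends to a homomorphism $r:A^{F_U}\to P_U$. By naturality, the class $\pi_U(o|_{F_U})\in H^2(F_U;L_j(P_U))$ is the obstruction to lifting
$$r\circ\sigma:F_U\to P_U/\Gamma_jP_U$$
to $P_U/\Gamma_{j+1}P_U$. But $r\circ\sigma$ is trivial, because its target is torsion-free. So this class vanishes. By Lemma \ref{lemsupport}(2), $\varepsilon_U(o|_{F_U})=0$ for each $U$. Hence $o=0$, which completes the induction.

\

It remains to see that a subgroup $F$ which lifts is $k$-admissible. Suppose that $w\in F$ acts non-trivially on a root subspace $U$ with $\dim U<k$. Replacing $w$ by a power, we may assume that its order is a power of a prime $p$. Proposition \ref{propprime} gives $p>k$, so $1\leq\dim U<p-1$. Thus $p$ is odd, which forces $\dim U\geq2$, $k\geq3$ and $p\geq5$.

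The space $U$ is the sum of its intersections with the spans of the irreducible components of the root system. Choose a component such that $w$ acts non-trivially on this intersection. It cannot be crystallographic, because a non-trivial rational representation of a cyclic $p$-group has dimension at least $p-1$. So it has type $I_2(m)$, $H_3$ or $H_4$. In each case $w$ acts as a non-trivial rotation on some plane spanned by roots; for $H_3$ and $H_4$ this follows from Table \ref{tabsylow}.

Taking a further power, we may assume that this rotation has order $p$. The orbit of one root of the plane then defines an arrangement of type $I_2(p)$. Orthogonal projection to the plane induces a homomorphism $A^{\langle w\rangle}\to G$, which sends $P$ into $G_0$ and the preimages of $w$ into $G\setminus G_0$. One of these preimages has finite order modulo $\Gamma_kP$. Since $k\geq3$, this contradicts Proposition \ref{propdihedral}.
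\end{proof}

\begin{cor}\label{corweyl}
If $W$ is a Weyl group, the conjugacy classes of finite subgroups of $A/\Gamma_kP$ correspond bijectively to the conjugacy classes of subgroups of $W$ of order prime to $k!$.
\end{cor}
\begin{proof}
A subgroup which lifts has order prime to $k!$, by Proposition \ref{propprime}. Conversely, root subspaces are rational, and a $p$-element acts trivially on a rational invariant subspace of dimension less than $p-1$. So a subgroup of order prime to $k!$ is $k$-admissible.
\end{proof}

\begin{ex}
The group $B_n/\gamma_kPB_n$ is torsion-free if and only if there is no prime $p$ with $k<p\leq n$. The least $k$ for which $A/\Gamma_kP$ is torsion-free is $7$ in types $E_7$ and $E_8$. It is $5$ in type $E_6$, and $3$ in types $F_4$, $H_3$ and $H_4$.
\end{ex}

\section{Artin groups of FC type and the Atiyah conjecture}\label{secfc}

We now turn to group algebras. We construct a ring containing the group algebra of $A$, filtered by subrings attached to the subsets of $S$, and prove by induction that these are division rings.

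\subsection{Hughes-free division rings}

Let $E*G$ be a crossed product of a division ring $E$ with a locally indicable group $G$. Let $\D$ be a division ring containing $E*G$ and generated by it. For $H\leq G$, write $\D_H$ for the division subring generated by $E*H$. The ring $\D$ is \emph{Hughes-free} if, whenever $H$ is finitely generated and $H/N\cong\Z$, coset representatives of $N$ in $H$ are linearly independent over $\D_N$.

Call a group \emph{poly-ordered} if it has a finite subnormal series with bi-orderable factors. Such groups are locally indicable. Residually torsion-free nilpotent groups, and in particular free groups, are bi-orderable. We use the following results.

\begin{enumerate}
\item[(H1)] A Hughes-free division ring is unique up to isomorphism over $E*G$ \cite{Hu1}. If $G$ is bi-ordered, it is the division subring generated by $E*G$ in the Malcev--Neumann series ring $E((G))$.
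\item[(H2)] A Hughes-free division ring exists if $G$ is poly-ordered \cite{Hu2}.
\item[(H3)] In a Hughes-free division ring, the independence above holds for all $N\triangleleft H\leq G$ \cite[Corollary 8.3]{Gra}.
\item[(H4)] For $\C[G]$ with $G$ locally indicable, the division closure in the algebra $\mathcal U(G)$ of affiliated operators is a Hughes-free division ring \cite{JL}.
\item[(H5)] Let $G$ be residually torsion-free nilpotent. The rank of a matrix over the group ring $E[G]$, taken in the Hughes-free division ring, is at least the rank of its image under any homomorphism to a division ring \cite{JZ}.
\item[(H6)] A crossed product of a division ring with a torsion-free virtually polycyclic group is a Noetherian domain \cite{KLM}, \cite[\S37]{Pa}.
\end{enumerate}

We need (H5) for crossed products. It follows by an algebraic form of Fell's absorption trick.

\begin{lem}\label{lemfell}
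Let $G$ be residually torsion-free nilpotent, let $\D$ be the Hughes-free division ring of $E*G$, and let $\psi:E*G\to\Lambda$ be a homomorphism to a division ring. Then $\rk_\Lambda\psi(X)\leq\rk_\D X$ for every matrix $X$ over $E*G$.
\end{lem}
\begin{proof}
Fix a bi-order on $G$. Sending $\sum e_g\bar g$ to $\sum\psi(e_g\bar g)\,g$ defines a homomorphism of division rings $\theta:E((G))\to\Lambda((G))$, whose target is the untwisted series ring. It maps $E*G$ into $\Lambda[G]$, and composing with the augmentation gives back $\psi$. By (H5) and (H1),
$$\rk_\Lambda\psi(X)\leq\rk_{\Lambda((G))}\theta(X)=\rk_{E((G))}X=\rk_\D X.\qedhere$$
\end{proof}

\subsection{Coproducts of division rings}

A ring is a \emph{fir} if all its one-sided ideals are free of unique rank. Submodules of free modules over a fir are free. The \emph{inner rank} $\rho_C(X)$ of a linear map $X:C^m\to C^n$ over a fir $C$ is the least rank of a finitely generated submodule containing its image. It bounds the rank of $X$ over any division ring to which $C$ maps, and it equals the rank of $X$ over the universal field of fractions of $C$ \cite[Chapter 7]{Co}.

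We also use Bergman's theorem \cite{Be}. A coproduct of two semisimple Artinian rings over a common semisimple Artinian subring is hereditary, and each of its projective modules is a direct sum of modules induced from the two factors. In particular a coproduct of division rings over a common division subring is a fir.

\begin{lem}\label{lemcoproduct}
Let $Q$ be a finite group, and let $R_1\supset R_0\subset R_2$ be division rings with compatible $Q$-gradings. Give $C=R_1*_{R_0}R_2$ the induced grading, and let $C'$ be its identity component. Assume that each homogeneous component of $C$ contains a unit. Then $C'$ is a fir, and
$$\rho_{C'}(X)=|Q|\,\rho_C(X)$$
for every $C$-linear map $X:C^m\to C^n$.
\end{lem}
\begin{proof}
For a $Q$-graded ring $B$, let $B^\sharp$ be the ring of $Q\times Q$ matrices whose $(x,y)$ entry lies in $B_{x^{-1}y}$. It is presented by $B$ and orthogonal idempotents $e_x$ with sum $1$, subject to $e_xb=be_{xq}$ for $b\in B_q$. Hence $C^\sharp=R_1^\sharp*_{R_0^\sharp}R_2^\sharp$.

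The grading of $R_i$ is supported on a subgroup $Q_i$, and its identity component is a division ring. So $R_i^\sharp$ is a product of matrix rings over that division ring, one for each coset of $Q_i$. Its simple right modules are the $e_xR_i^\sharp$. By Bergman's theorem, $C^\sharp$ is hereditary and its projective right modules are direct sums of modules $e_xC^\sharp$.

Conjugating by a diagonal matrix of homogeneous units identifies $C^\sharp$ with the full matrix ring over $C'$, and the $e_x$ with the diagonal matrix units. By Morita equivalence, all right ideals of $C'$ are free. The same holds on the left. Ranks are unique because $C'$ lies in the fir $C$, which embeds in a division ring. So $C'$ is a fir.

We work with right modules. As $C$ is free of rank $|Q|$ over $C'$, we have $\rho:=\rho_{C'}(X)\leq|Q|\rho_C(X)$. Let $\mathfrak F$ be the set of $C'$-submodules of $C^n$ of rank $\rho$ containing the image of $X$. For $F_1,F_2\in\mathfrak F$, the sequence
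$$0\to F_1\cap F_2\to F_1\oplus F_2\to F_1+F_2\to0$$
splits. Its outer terms are therefore finitely generated, and their ranks add up to $2\rho$. Both contain the image of $X$, so both have rank $\rho$. Thus $\mathfrak F$ is closed under sums.

It is also closed under right multiplication by homogeneous units. Pick such a unit $u_q$ in each degree, and any $F\in\mathfrak F$. Then $\sum_qFu_q$ is a $C$-submodule belonging to $\mathfrak F$. Its rank over $C$ is at least $\rho_C(X)$, so $\rho\geq|Q|\rho_C(X)$.
\end{proof}

\subsection{The Atiyah conjecture}

From now on $A$ is of FC type. For $T\subset S$ we abbreviate $A^{W_T}$ to $A^T$. Godelle and Paris \cite[Theorem 2.2]{GP} constructed a $W_T$-equivariant retraction of the Salvetti complex of $S$ onto that of $T$. It induces a homomorphism
$$r_T:A^T\to A_T$$
which is the identity on $A_T$ and commutes with the projections to $W_T$.

If $T$ is not spherical, there are $s,t\in T$ with $m_{st}=\infty$. Put $T_1=T\setminus\{s\}$, $T_2=T\setminus\{t\}$ and $T_0=T_1\cap T_2$. Then $W_T=W_{T_1}*_{W_{T_0}}W_{T_2}$, and similarly for $A_T$. Taking preimages in $A$, we also get $A^T=A^{T_1}*_{A^{T_0}}A^{T_2}$.

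\begin{lem}\label{lempoly}
The group $P$ is poly-ordered.
\end{lem}
\begin{proof}
We use induction on $|S|$. If $S$ is spherical, $P$ is residually torsion-free nilpotent by \cite{Ma1}. Otherwise, split $S$ as above and consider the homomorphism
$$P\longrightarrow\prod_{a\in A}\big(P_{S_1}\times P_{S_2}\big),\qquad g\longmapsto\big(r_{S_1}(a^{-1}ga),\,r_{S_2}(a^{-1}ga)\big)_a.$$
Its kernel meets every conjugate of $A_{S_1}$ and of $A_{S_2}$ trivially. So the kernel acts freely on the Bass--Serre tree, and is free. Cartesian products and subgroups of bi-orderable groups are bi-orderable. By induction, the image is therefore poly-ordered.
\end{proof}

The group $W$ has a subgroup of finite index which embeds in a right-angled Artin group \cite{HW}, and such groups are residually torsion-free nilpotent \cite{DK}. So we can fix a residually torsion-free nilpotent normal subgroup $W'$ of finite index in $W$. Let $A'=A^{W'}$ and $Q=W/W'$. By Lemma \ref{lempoly}, $A'$ is poly-ordered.

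Let $K$ be a field, and let $\D$ be the Hughes-free division ring of $K[A']$, given by (H2). By (H1), the conjugation action of $A$ extends to $\D$. We can thus form the crossed product $R=\D*Q$, which contains $K[A]=K[A']*Q$.

For $T\subset S$, let $Q_T$ be the image of $W_T$ in $Q$, and let $\D_T=\D_{A'\cap A^T}$. Choose lifts $\tilde q\in A^T$ of the elements $q\in Q_T$, and set
$$R_T=\bigoplus_{q\in Q_T}\D_T\,\tilde q.$$
This is a graded subring of $R$. It contains $K[A^T]$ and has dimension $|Q_T|$ over $\D_T$. Note that $R_S=R$, and that $\D_P\subset\D_T$ for every $T$.

\begin{prop}\label{propspherical}
If $T$ is spherical, then $R_T$ is a division ring.
\end{prop}
\begin{proof}
Since $W'$ is torsion-free, $A'\cap A^T=P$ and $\D_T=\D_P$. By Proposition \ref{propprime}, there is $k$ such that $A_T/\Gamma_kP_T$ is torsion-free. Let $N=r_T^{-1}(\Gamma_kP_T)$. Then $N\subset P$, and $A^T/N\cong A_T/\Gamma_kP_T$ is torsion-free and virtually polycyclic.

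By (H3), the subring of $\D_P$ generated by $\D_N$ and $P$ is a crossed product $B_0=\D_N*(P/N)$. Consequently the subring of $R_T$ generated by $\D_N$ and $A^T$ is a crossed product $B=\D_N*(A^T/N)$. By (H6), both are Noetherian domains. In particular $\D_P$ is the Ore field of fractions of $B_0$, so every element of $R_T$ has the form $u^{-1}x$ with $0\neq u\in B_0$ and $x\in B$.

Let $0\neq x\in B$. As $B$ is a domain, right multiplication by $x$ is injective on $R_T$. It is $\D_P$-linear, hence bijective. So $x$ has a left inverse in $R_T$, and so does every non-zero element of $R_T$.
\end{proof}

\begin{prop}\label{propall}
For every $T\subset S$, the ring $R_T$ is a division ring.
\end{prop}
\begin{proof}
We use induction on $|T|$. By Proposition \ref{propspherical}, we may assume that $T$ is not spherical, and split it as above. The rings $R_{T_i}$ are division rings graded by $Q_T$. Let $C=R_{T_1}*_{R_{T_0}}R_{T_2}$, with identity component $C'$.

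The splitting of $A^T$ gives a graded homomorphism $K[A^T]\to C$, so each component of $C$ contains a unit. The inclusions of the $R_{T_i}$ in $R_T$ give a graded homomorphism $C\to R_T$, which sends $C'$ to $\D_T$. The composite of these two maps is the inclusion of $K[A^T]$ in $R_T$.

Let $X$ be a matrix over $K[A^T]$. In the bases given by the $\tilde q$, it becomes a matrix $X'$ over $K[A'\cap A^T]$. This matrix describes $X$ both as a $C'$-linear map between free $C$-modules and as a $\D_T$-linear map between free $R_T$-modules. By Lemma \ref{lemcoproduct}, $C'$ is a fir. We claim that
\begin{equation}\label{eqrank}
\rk_{\D_T}X'=\rho_{C'}(X').
\end{equation}
The left side is at most the right side, since $C'$ maps to $\D_T$.

For the other inequality, let $G=W'\cap W_T=(A'\cap A^T)/P$. By (H3), the subring of $\D_T$ generated by $\D_P$ and $A'\cap A^T$ is a crossed product $\D_P*G$, and $\D_T$ is its Hughes-free division ring. The ring $C'$ contains $\D_P\subset R_{T_0}$. Elements of $A^T$ conjugate $\D_P$ in $C$ as they do in $R$, because this is true for elements of $A^{T_1}$ and of $A^{T_2}$. So we get a homomorphism $\D_P*G\to C'$ extending the one on $K[A'\cap A^T]$. Compose it with the embedding of $C'$ in its universal field of fractions. Lemma \ref{lemfell} then gives $\rho_{C'}(X')\leq\rk_{\D_T}X'$, which proves \eqref{eqrank}.

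By \eqref{eqrank} and Lemma \ref{lemcoproduct}, the $\D_T$-rank of every matrix over $K[A^T]$ is divisible by $|Q_T|$.

Finally let $x\in R_T$. The rational closure of $K[A^T]$ in $R_T$ is a subring containing $\D_T$ and the $\tilde q$, so it is all of $R_T$. By Cramer's rule \cite[\S7.1]{Co}, for some $n$ the matrix $x\oplus I_n$ can be turned into a matrix over $K[A^T]$ by multiplying on both sides by invertible matrices over $R_T$. Hence the dimension of $xR_T$ over $\D_T$ is divisible by $|Q_T|$, which is the dimension of $R_T$. So $x=0$ or $xR_T=R_T$.
\end{proof}

We can now state our main result.

\begin{thm}\label{thmatiyah}
Let $A$ be an Artin group of FC type, for instance a spherical Artin group.
\begin{enumerate}
\item For every field $K$, the algebra $K[A]$ embeds in a division ring. In particular it has no zero divisors.
\item The group $A$ satisfies the strong Atiyah conjecture over $\C$: every matrix over $\C[A]$ has integral von Neumann rank.
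\end{enumerate}
\end{thm}
\begin{proof}
The first statement is Proposition \ref{propall} for $T=S$.

For the second, take $K=\C$. By (H4) and (H1), we may identify $\D$ with the division closure of $\C[A']$ in $\mathcal U(A')$. Since $A'$ is normal of finite index, $\mathcal U(A)=\mathcal U(A')*Q$. So $R=\D*Q$ is a division subring of $\mathcal U(A)$ containing $\C[A]$. Gaussian elimination over $R$ brings any matrix over $\C[A]$ to the form $I_r\oplus0$. Multiplication by invertible matrices over $\mathcal U(A)$ preserves the von Neumann rank, which is therefore the integer $r$.
\end{proof}

\end{document}
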